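# Sharp Differentiability Thresholds for Quasi-periodic Invariant Tori in Bifurcation Theory of Equilibrium Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Shang proved a KAM theorem for finitely differentiable vector fields with several time scales. In its simplest case it requires more than $5\tau+8$ derivatives, where $\tau$ is the Diophantine exponent. We determine how many derivatives are needed. For the persistence of *every* torus satisfying the Melnikov conditions, the threshold is $2\tau$, and a Dini condition suffices at the endpoint. For the persistence of *most* $n$-dimensional tori of a non-degenerate family, the threshold is
$$l_*=\frac32(n-1)+\frac1{2(n-1)},$$
which for $n\ge3$ is smaller than every admissible value of $2\tau$. Counterexamples show that neither number can be lowered when the normal dimension is unrestricted.

## 1. Introduction

Near a multiple Hopf or zero-multiple Hopf point, the truncated normal form on the centre manifold often has quasi-periodic invariant tori. Their survival in the full equation is a KAM problem with two special features: several time scales are present, and the centre manifold has only finitely many derivatives. Li and Shang [LS] studied this problem in the form
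$$
\begin{aligned}
\dot I_1&=\varepsilon^{q_1}[A_1I_1+\varepsilon^{q_2}g_1],&\qquad \dot\varphi_1&=\varepsilon^{q_5}[\omega_1+\varepsilon^{q_6}g_3],\\
\dot I_2&=\varepsilon^{q_3}[A_2I_2+\varepsilon^{q_4}g_2],& \dot\varphi_2&=\omega_2+\varepsilon^{q_7}g_4 .
\end{aligned}\tag{1.1}
$$
Here $I=(I_1,I_2)\in\mathbb R^m$ and $\varphi=(\varphi_1,\varphi_2)\in\mathbb T^n$. The coefficients $A_i,\omega_i$ depend on a parameter $\xi$ and on $\varepsilon$. The functions $g_i(I,\varphi;\xi,\varepsilon)$ are $C^l$ in $(I,\varphi)$ and $C^\alpha$ in $\xi$. Their main theorem assumes
$$l>2(\alpha+1)(\tau+2)+\alpha\tau,\qquad \tau>\alpha n-1 .$$
For $\alpha=1$ this means $l>5n+3$.

Finitely differentiable KAM theory rests on analytic smoothing [M66, Z, P82]. For vector fields on the torus, the critical number of derivatives is $\tau+1$. Paulusch [Pa] treats the Dini endpoint, and Pöschel [P21] allows the derivatives to be measured in $L^2$; see also [TL1]. Tong and Li [TL2] need less for perturbations with lacunary spectrum. For Lagrangian tori the critical number is $2\tau+2$ [S, A, CW], and sets of positive measure have been obtained under the same assumption [B, K].

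For tori with elliptic normal directions, the closest results are those of Chierchia and Qian [CQ], Wagener's version [W] of Moser's modifying terms theorem [M67], and [LS]. I know of no sharp threshold in this setting. Nor do I know of a result that gives most tori, for all Hölder perturbations, below the threshold for individual tori.

Several of the tools are borrowed. We correct the embedding of the torus directly, as in the parameterization method [LGJV]. We use Rüssmann's $L^2$ estimate of small divisors [R75] and a slowly convergent iteration in the spirit of [R10, P21]. The averaging lemma of Section 5 is akin to velocity averaging [GLPS], and its proof by boundedly many changes of scale resembles [G].

## 2. Statement of results

The parameter set $\Pi\subset\mathbb R^{n_3}$ is bounded, convex and open, and $\alpha\ge1$ is an integer. All $\xi$-derivatives up to order $\alpha$ are assumed continuous. We take $\varepsilon$ below a fixed constant. Constants $c,C$ do not depend on $\varepsilon$, nor on $\gamma$ unless we say so.

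**a)** We keep the structural assumptions of [LS].

**(H1)** The exponents are non-negative, and $q_1>q_3\ge q_5$, $q_7\ge q_2+q_5$, $0<q_2\le\min\{q_4,q_6\}$.

**(H2)** Each $A_i$ is diagonalizable. Its eigenvalues, the diagonalizing matrix and the inverse of that matrix are bounded in $C^\alpha(\Pi)$. The eigenvalues of $A_i$ are at distance at least $c_0$ from $0$ and from each other. The $\xi$-derivatives of orders $1,\dots,\alpha$ of $\omega^0=(\omega_1,\varepsilon^{-q_5}\omega_2)$ are bounded.

In the time $\varepsilon^{q_5}t$, with $x=(I,\varphi)$, system (1.1) becomes
$$\dot x=(A^0I,\omega^0)+Pf(x;\xi),\qquad f=\varepsilon^{q_2}(g_1,\dots,g_4).\tag{2.1}$$
Here $A^0=\bar AT$, $\bar A=\operatorname{diag}(A_1,A_2)$, $P=\operatorname{diag}(P_1,P_2)$, and, in scalar blocks,
$$
\begin{gathered}
T=\operatorname{diag}(\varepsilon^{q_1-q_5},\varepsilon^{q_3-q_5}),\qquad
P_1=\operatorname{diag}(\varepsilon^{q_1-q_5},\varepsilon^{q_3+q_4-q_2-q_5}),\\
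P_2=\operatorname{diag}(\varepsilon^{q_6-q_2},\varepsilon^{q_7-q_2-q_5}).
\end{gathered}
$$
Thus $P_1\le T\le1$ and $P_2\le1$. Let $t_b$ and $p_b$ be the diagonal entries of $T$ and $P_1$, and let $\mu_b^0$ be the corresponding eigenvalues of $A^0$. With $\mu^0_0=t_0=0$ we have
$$|\mu_a^0-\mu_b^0|\ge c\max(t_a,t_b),\qquad 0\le a<b\le m.\tag{2.2}$$
Put $\mathcal A^0=\operatorname{diag}(A^0,0)$, a matrix of size $m+n$.

We multiply $f$ by a cut-off equal to $1$ near $I=0$, and write $f=\sum_{j\ge0}\Delta_jf$ for its Littlewood–Paley decomposition in $x$. Let $\|\cdot\|_{\infty,\alpha}$ be the supremum of a function and of its $\xi$-derivatives up to order $\alpha$. Set
$$\|f\|_l=\sup_j2^{jl}\|\Delta_jf\|_{\infty,\alpha},\qquad \|f\|_*=\sum_j2^{2\tau j}\|\Delta_jf\|_{\infty,\alpha}.$$
For $g_i$ bounded in the class $C^{l,\alpha}$ of [LS], we have $\|f\|_l=O(\varepsilon^{q_2})$. If $l>2\tau$, then $\|f\|_*\le C\|f\|_l$. When $2\tau$ is an integer, $\|f\|_*$ is also finite if the derivatives of order $2\tau$ are Dini continuous. We write $\hat C^s$ for the Hölder–Zygmund classes.

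**Definition 2.1.** A *reducible torus* with data $(\omega^*,\mathcal A^*)$ consists of a map $K$ that is $C^1$-close to $K_0(\theta)=(0,\theta)$, and a continuous matrix $M(\theta)$ close to the identity, with two properties:

- the curves $K(\theta+t\omega^*)$ solve (2.1);
- $PM(\theta+t\omega^*)e^{t\mathcal A^*}$ solves the variational equation along them.

In particular the torus is a graph over $\mathbb T^n$.

**Theorem 1.** *Assume (H1) and (H2), and let $\tau\ge1$, $0<\gamma\le1$ and $\|f\|_*\le c\gamma$. There are $\omega^*,\mathcal A^*,K,M$, continuous in $\xi\in\Pi$, with the following properties. The matrix $\mathcal A^*$ has the semisimple eigenvalue $\mu_0^*=0$ of multiplicity $n$ and simple eigenvalues $\mu_1^*,\dots,\mu^*_m$, and*
$$
\begin{gathered}
|P_2^{-1}(\omega^*-\omega^0)|+p_b^{-1}|\mu_b^*-\mu_b^0|+|\mathcal A^*-\mathcal A^0|\le C\|f\|_*,\\
\|K-K_0\|_{C^1}+|M-1|\le C\gamma^{-1}\|f\|_* .
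\end{gathered}
$$
*They define a reducible torus for every $\xi$ in the set $\Pi_\gamma$ on which*
$$|\mathrm i\langle k,\omega^*\rangle+\mu_a^*-\mu_b^*|\ge\gamma|k|^{-\tau},\qquad k\ne0,\quad 0\le a,b\le m.\tag{2.3}$$
*If $l>2\tau$ and $\|f\|_l\le c\gamma$, they can be chosen so that, in addition:*

1. *For $|\beta|\le\alpha$, the norm of $\partial_\xi^\beta(K-K_0)$ in $\hat C^{\,l-\tau-|\beta|(\tau+1)}(\mathbb T^n)$ is at most $C\gamma^{-1-|\beta|}\|f\|_l$, whenever this exponent is positive.*
2. *For $\nu\le\alpha$ and $l>(\nu+1)(\tau+1)$, the $C^\nu(\Pi)$ norms of $P_2^{-1}(\omega^*-\omega^0)$ and $p_b^{-1}(\mu_b^*-\mu_b^0)$ are at most $C\gamma^{-\nu}\|f\|_l$.*

**Remark 2.1.** The divisors in (2.3) are those of [LS]. The hypothesis on $l$ is now independent of $\alpha$. The smallness condition is $\varepsilon^{q_2}\le c\gamma$ in place of $\varepsilon^{q_2}=o(\gamma^{\alpha+1})$. The torus loses $\tau$ derivatives in place of at least $(\alpha+3)(\tau+1)+\alpha+2$. Since all objects are defined on $\Pi$, statements 1 and 2 give Whitney smoothness on $\Pi_\gamma$.

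**b)** For measure estimates we assume non-degeneracy of order $\alpha$.

**(H3)** There is $c_2>0$ with the following property. For every unit vector $u\in\mathbb R^n$ and every cube $Q$ of side at most $c_2$, there are $0\le q\le\alpha$ and a unit vector $v$ such that $|\partial_v^q\langle u,\omega^0\rangle|\ge c_2$ on $Q\cap\Pi$.

By compactness, this follows from the rank conditions of [LS, Theorem 2(i)] when they hold on $\overline\Pi$. For $\alpha=1$ it covers Kolmogorov's condition.

For a constant $K^*$ fixed in Section 5, let $\mathfrak m(\gamma)$ be the measure of the set where
$$|\mathrm i\langle k,\omega^0\rangle+\mu^0_a-\mu^0_b|<2\gamma\quad\text{for some }a,b\text{ and }0<|k|\le K^*.$$
This involves only finitely many unperturbed divisors. If they are independent of $\varepsilon$ and vanish only on null sets, then $\mathfrak m(\gamma)\to0$ as $\gamma\to0$. If their imaginary parts satisfy a bound of type (H3), then $\mathfrak m(\gamma)=O(\gamma^{1/\alpha})$ by Lemma A.1.

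**Theorem 2.** *Assume (H1)–(H3), $\tau\ge1$ and $\tau>\alpha n-1$. Suppose that either $\alpha=1$ and $\|f\|_*\le c\gamma$, or $l>(\alpha+1)(\tau+1)$ and $\|f\|_l\le c\gamma^\alpha$. Then*
$$\operatorname{meas}(\Pi\setminus\Pi_\gamma)\le C\gamma^{1/\alpha}+\mathfrak m(\gamma).$$

For $\alpha=1$ and $n\ge2$ this gives most tori when $l>2(n-1)$. One can go lower by discarding a further small set of parameters, which depends on $f$.

**Theorem 3.** *Assume (H1)–(H3) with $\alpha=1$ and $n\ge2$, and let*
$$l>l_*=\frac32(n-1)+\frac1{2(n-1)} .$$
*For each $0<\gamma\le1$ there is $c(\gamma)>0$ with the following property. If $\|f\|_l\le c(\gamma)$, then (2.1) has a reducible torus of class $C^{n-1}$, with Diophantine frequencies, for all $\xi$ outside a set of measure at most $C\gamma+\mathfrak m(\gamma)$.*

**c)** Both thresholds are optimal, already for systems with one time scale. An *invariant graph* means the graph of a continuous function $\mathbb T^n\to\{|I|\le1\}$ that is invariant under the flow.

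**Theorem 4.** *Let $n\ge2$.*

*(i) Let $\tau\ge n-1$ and $1<q\le\infty$. Theorem 1 is false if $\|f\|_*$ is replaced by the $\ell^q$ norm of the sequence $2^{2\tau j}\|\Delta_jf\|_{\infty,\alpha}$. Moreover, for every $l<2\tau$ there are $m$, a pair $(\omega,A)$ satisfying (2.3) for some $\gamma$, and analytic $g$ arbitrarily small in $C^l$, such that $\dot I=AI+g(I,\varphi)$, $\dot\varphi=\omega$ has no invariant graph.*

*(ii) For every $l<l_*$ there are $m$ and a matrix $A$ with the following properties. The family*
$$\dot I=\xi_0\,(AI+g(I,\varphi)),\qquad\dot\varphi=\xi_0\,(1,y),\qquad \xi=(\xi_0,y)\in(1,2)\times(0,1)^{n-1},$$
*satisfies (H2) and (H3) with $\alpha=1$, and $\mathfrak m(\gamma)\to0$. For every $\epsilon>0$ there is a $C^\infty$ function $g$, of $C^l$ norm at most $\epsilon$ on $|I|\le1$, for which the parameters admitting an invariant graph lie in a set of measure at most $\epsilon$.*

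**Remark 2.2.** In (ii), and in the second part of (i), the dimension $m$ grows as $l$ approaches the threshold. I do not determine the thresholds for fixed small $m$, nor what happens at $l=l_*$. The exponent in Theorem 2 for $\alpha\ge2$ is not claimed to be optimal.

## 3. Approximation lemmas

Let $H$ be a large constant, to be fixed in Section 4. Put
$$N_j=2^j,\quad r_j=N_j^{-1},\quad\sigma_j=\gamma N_j^{-\tau},\quad s_j=\frac{\sigma_j}{H^{\tau+2}N_j},\quad R_j=\min(1,N_jP_1).$$
The diagonal matrices $R_j$ increase with $j$, and $P_1\le R_j\le N_jP_1$.

"The strip $r$" means $|\operatorname{Im}\theta|<r$. For a function analytic on a strip and $C^\alpha$ on an open subset of $\Pi$, set
$$|F|_j=\sum_{|\beta|\le\alpha}\frac{s_j^{|\beta|}}{\beta!}\sup|\partial_\xi^\beta F| .$$
This norm is submultiplicative and decreases with $j$. We write $\langle F\rangle$ for the mean over $\mathbb T^n$. Let $S_N$ be the Fourier multiplier $\psi(k/N)$, where $\psi$ is smooth and even, equals $1$ for $|k|\le1$, and vanishes for $|k|\ge2$.

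**Lemma 1.**

1. *$\Delta_jf$ is entire in $x$, and its norm $\|\cdot\|_{\infty,\alpha}$ on $|\operatorname{Im}x|\le8r_j$ is at most $C$ times its norm on the real domain.*
2. *If $F_j$ is analytic and bounded by $N_j^{-s}$ on the strip $r_{j+1}$, with $s>0$, then $\|\sum F_j\|_{\hat C^s}\le C$.*
3. *On every strip, $|S_NF|_j\le C|F|_j$ and $|(1-S_N)F|_j\le C_pN^{-p}|\partial^p_\theta F|_j$.*
4. *Suppose $|\operatorname{Im}K|\le2r_j$ and $s_j^{|\beta|}|\partial_\xi^\beta K|\le r_j$ for $1\le|\beta|\le\alpha$. For analytic $\phi$ we have $|\phi(K)|_j\le C\|\phi\|_{\infty,\alpha}$, the latter norm being taken on $|\operatorname{Im}x|\le3r_j$.*

**Proof.** Statement 1 is Bernstein's inequality, and 2 is the inverse approximation lemma of [Z]. Statement 3 is Jackson's inequality on each torus $\operatorname{Im}\theta=\text{const}$. Statement 4 follows from the chain rule and Cauchy's inequality. ∎

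## 4. Proof of Theorem 1

### a) Outline of the proof

A *state* consists of the following objects, real for real $\theta$ and defined for all $\xi\in\Pi$:

- a vector $\lambda=(\lambda',\lambda'')\in\mathbb R^m\times\mathbb R^n$ and a function $U(\theta)\in\mathbb R^{m+n}$;
- a constant matrix $J$ and a matrix $Y(\theta)$, both of size $(m+n)\times m$.

It determines
$$K=((A^0)^{-1}P_1\lambda',\theta)+PU,\qquad\omega=\omega^0-P_2\lambda'',$$
$$\mathcal A=\mathcal A^0+(JP_1,0)=\begin{pmatrix}A&0\\B&0\end{pmatrix},\qquad Z=\binom01+\partial_\theta U\,P_2,\qquad M=(Y,Z).$$
The matrix $(A^0)^{-1}P_1$ is bounded in $C^\alpha$. Let $\mu_0=0,\mu_1,\dots,\mu_m$ be the eigenvalues of $\mathcal A$ (Lemma A.2), and put $d_{kab}=\mathrm i\langle k,\omega\rangle+\mu_a-\mu_b$.

At step $j$ we replace $f$ by $f_j(x)+h_j(\theta)$ and define
$$
\begin{gathered}
e=\lambda+\mathcal A^0U+f_j(K)+h_j-\partial_\omega U,\\
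L=\partial_\omega-\mathcal A^0-Df_j(K)P,\qquad E=-LY-YA-ZB .
\end{gathered}
$$
Then $Pe$ is the error in the invariance equation, and $E$ is the error in the reduction of the variational equation. Differentiating $e$, and applying the product rule, we get
$$LZ=-\partial_\theta(e-h_j)P_2,\qquad L(Mw)=M(\partial_\omega-\mathcal A)w-\mathcal Ew,\qquad\mathcal E=(E,-LZ).\tag{4.1}$$

The frame $M$ reduces the whole of $L$, including the coupling from the normal to the tangential directions. Inverting $L$ on frequencies up to $N$ therefore costs only $N^\tau$. An error of size $N^{-2\tau}$ produces a correction of size $N^{-\tau}$, whose square again has size $N^{-2\tau}$. This explains the threshold. The weights $R_j$ make the estimates uniform in the time scales. The functions $h_j$, and the functions $v_j$ below, are needed only for Theorem 3.

### b) Iteration Lemma

Let $\kappa_j>0$ satisfy $\Theta^{-1}\le\kappa_{j+1}/\kappa_j\le\Theta$, and put $\kappa=\sum\kappa_j$. Let $f_j$ be real entire functions with $f_0=0$ and
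$$\|f_{j+1}-f_j\|_{\infty,\alpha}\le\kappa_j\sigma_j/N_j\quad\text{on }|\operatorname{Im}x|\le4r_j.\tag{4.2}$$
Start from $\lambda=U=J=h_0=0$, $Y_0=\binom10$ and $\Pi_{-1}=\Pi$. Then $e_0=E_0=0$.

We consider two sets of estimates. The first concerns the increments from state $i$ to state $i+1$, on all of $\Pi$ and on the strip $r_{i+1}$:
$$
\begin{gathered}
|\delta\lambda|_i\le C_H\kappa_i\sigma_iN_i^{-\tau},\qquad|\delta U|_i+N_i^{-1}|\partial_\theta\delta U|_i\le C_H\kappa_iN_i^{-\tau},\\
|\delta YR_i^{-1}|_i\le C_H\kappa_i,\qquad|\delta JP_1R_i^{-1}|_i\le C_H\kappa_i\sigma_i .
\end{gathered}\tag{4.3}
$$
The second concerns state $j$, on the $s_j$-neighbourhood of $\Pi_{j-1}$ in $\Pi$ and on the strip $r_j$:
$$|e_j|_j\le\kappa_j\sigma_jN_j^{-\tau},\qquad|E_jR_j^{-1}|_j\le\kappa_j\sigma_j,\qquad|h_j|_j\le\kappa_j\sigma_j/N_j.\tag{4.4}$$

**Lemma 2 (Iteration Lemma).** *Let $H$ be large in terms of $\Theta$, and then let $\kappa$ be small. Assume (4.3) for $i<j$ and (4.4) for $j$. Let $\Pi_j\subset\Pi_{j-1}$ be any set on which state $j$ satisfies*
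$$|d_{kab}|\ge\tfrac12\gamma|k|^{-\tau},\qquad0<|k|\le4HN_j.\tag{4.5}$$
*Suppose that real analytic $h_{j+1}$ and $v_j$ are given on the $s_j$-neighbourhood $O$ of $\Pi_j$ and on the strip $r_j$. Put*
$$F_j=(f_{j+1}-f_j)(K_j)+h_{j+1}-h_j,$$
*and assume*
$$|h_{j+1}|_j\le\frac{\kappa_{j+1}\sigma_{j+1}}{N_{j+1}},\qquad|v_j|_j\le\kappa_jN_j^{-\tau},\qquad|F_j-L_jv_j|_j\le\kappa_j\sigma_jN_j^{-\tau}.\tag{4.6}$$
*Then there is a state $j+1$ satisfying (4.3) for $i=j$ and (4.4) for $j+1$.*

### c) Proof of Theorem 1

We may assume $f\ne0$. Take $f_j=\sum_{i<j}\Delta_if$, $h_j=v_j=0$, and
$$\kappa_j=C\gamma^{-1}\sum_i2^{-|i-j|}N_i^{2\tau}\|\Delta_if\|_{\infty,\alpha}.$$
Then $\kappa\le C\|f\|_*/\gamma$. Conditions (4.2) and (4.6) hold by Lemma 1, because $\tau\ge1$. Let $\Pi_j$ be the subset of $\Pi_{j-1}$ where (4.5) holds.

By (4.3), $K_j$ converges in $C^1$, and $M_j,\omega_j,J_j$ converge, all uniformly on $\Pi$. The limits satisfy the stated bounds by Lemma A.2. Furthermore,
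$$|d^*_{kab}-d^{(j)}_{kab}|\le C_H\kappa\sigma_j\qquad(|k|\le4HN_j).\tag{4.7}$$
Hence $\Pi_\gamma\subset\Pi_j$ for every $j$. On $\bigcap\Pi_j$ the errors $e_j$ and $\mathcal E_j$ tend to zero, while $f_j\to f$ in $C^1$. Integrate the equations for $K_j$ and $M_j$ along $\theta+t\omega_j$ and pass to the limit. This gives a reducible torus.

If $l>2\tau$, take instead $\kappa_j=C\gamma^{-1}\|f\|_lN_j^{2\tau-l}$. The increments of $K$ are then $O(\gamma^{-1}\|f\|_lN_j^{\tau-l})$. Those of $\lambda$ and $J$ are $O(\|f\|_lN_j^{\tau+1-l})$. Each $\xi$-derivative costs a factor $C\gamma^{-1}N_j^{\tau+1}$. Statements 1 and 2 follow from Lemmas 1 and A.2. ∎

### d) Proof of the Iteration Lemma

We drop the index $j$ from the state and from $N,\sigma,s,R,v,F$, and write $+$ for $j+1$. All norms are $|\cdot|_j$. Constants $C$ are independent of $H$, and constants $C_H$ are not. Cauchy's inequality is used a fixed number of times, on strips between $r_j$ and $r_{j+1}$.

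**d1) Preliminary bounds.** Sum (4.3), using $|R_iP_1^{-1}|\le N_i$ and $\tau\ge1$. This gives
$$|\lambda|+|J|\le C_H\gamma\kappa,\qquad|U|+|\partial_\theta U|+|(Y-Y_0)R^{-1}|\le C_H\kappa .$$
Therefore $|M-1|\le C_H\kappa$, $|PYR^{-1}|\le C$ and $|\partial_\theta YR^{-1}|\le C_H\kappa N$.

Since $s_j/s_i=(N_i/N_j)^{\tau+1}$, the same summation gives, for $1\le|\beta|\le\alpha$ and in the supremum norm,
$$s^{|\beta|}\Big(N^\tau|\partial_\xi^\beta K|+\sigma^{-1}|\partial_\xi^\beta(JP_1)|+s^{-1}|\partial_\xi^\beta\lambda|\Big)\le C_H\kappa.\tag{4.8}$$
Also $K$ is real on the real torus, so $|\operatorname{Im}K|\le2r_j$. Thus Lemma 1(4) applies. By (4.2), on $|\operatorname{Im}x|\le3r_j$ the first two derivatives of $f_j$ and $f_+$ are $O(\gamma\kappa)$, and $Df_+-Df_j=O(\kappa_j\sigma)$.

By (4.8) and Lemma A.2,
$$s^{|\beta|}|\partial^\beta_\xi d_{kab}|\le(CH^{-\tau-1}+C_H\kappa)\sigma\qquad(|k|\le4HN,\ 1\le|\beta|\le\alpha).$$
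For large $H$ and small $\kappa$ this is much smaller than $\gamma(4HN)^{-\tau}$. Together with (4.5), it shows that Lemma A.3 applies on $O$. Finally, (4.1) and (4.4) give $|\mathcal E|\le C\kappa_j\sigma$.

**d2) Correction of the torus.** Let
$$G=1+\big(\partial_If_j(K)(A^0)^{-1}P_1,\ \partial_\theta U\,P_2\big)=1+O(C_H\kappa).$$
Choose the constant $\delta\lambda$ so that
$$z=M^{-1}(e+F-Lv+G\,\delta\lambda)$$
has mean zero. Then $|\delta\lambda|+|z|\le C\kappa_j\sigma N^{-\tau}$.

Solve $(\partial_\omega-\mathcal A)w=S_{HN}z$ by Lemma A.3, and put $\delta U=v+Mw$. We have $|w|+|\delta U|+|\delta K|\le C_H\kappa_jN^{-\tau}$. Substitution and (4.1) give
$$e_+=M(1-S_{HN})z+\mathcal Ew+\partial_\theta\delta U\,P_2\,\delta\lambda''+\big[f_+(K_+)-f_+(K)-Df_j(K)\delta K\big].$$
The first term is at most $CH^{-1}\kappa_j\sigma N^{-\tau}$. The bracket is at most $C\kappa_j\sigma|\delta K|+C\gamma\kappa|\delta K|^2$. The other two terms are at most $C_H\kappa_j^2\sigma N^{-\tau}$. Hence
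$$|e_+|\le(C/H+C_H\kappa)\,\kappa_j\sigma N^{-\tau}.\tag{4.9}$$

**d3) Correction of the frame.** We have
$$L-L_+=-\delta\omega\cdot\partial_\theta+(Df_+(K_+)-Df_j(K))P,$$
and so $|(L-L_+)YR^{-1}|\le(C+C_H\kappa)\kappa_j\sigma$. By (4.1) and (4.9), $|L_+Z_+|\le C_H\kappa_j\sigma$. Therefore
$$L_+\delta Z=L_+Z_+-LZ+(L-L_+)Z$$
is $O(C_H\kappa_j\sigma)$ too. On the other hand, we know only that $|\delta Z|\le C_H\kappa_jN^{1-\tau}$, so the new error term $\delta Z\,B$ is too large.

To remove it, take $\Gamma$ from Lemma A.2(2) and put $\tilde Y=Y-\delta Z\,\Gamma$. The resulting error is
$$\tilde E=-L_+\tilde Y-\tilde YA-Z_+B=E+(L-L_+)Y+(L_+\delta Z)\Gamma+\delta Z(\Gamma A-B).$$
We have $|\Gamma R^{-1}|\le C_H\gamma\kappa$ and $|(\Gamma A-B)R^{-1}|\le C_H\gamma\kappa/N$. It follows that
$$|\tilde ER^{-1}|\le(C+C_H\kappa)\kappa_j\sigma .$$

Put $\tilde M=(\tilde Y,Z_+)$, $\tilde{\mathcal E}=(\tilde E,-L_+Z_+)$ and $y=\tilde M^{-1}\tilde E$. Define $\delta J$, $W$ and $Y_+$ by
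$$\delta J\,P_1=\langle y\rangle,\qquad\partial_\omega W-\mathcal AW+WA=S_{HN}y-\langle y\rangle,\qquad Y_+=\tilde Y+\tilde MW .$$
Lemma A.3 gives $|WR^{-1}|\le C_H\kappa_j$. A direct computation yields
$$E_+=\tilde M(1-S_{HN})y+\tilde{\mathcal E}W-\tilde M(\delta\omega\cdot\partial_\theta W+W\delta A).$$
Each term ends with a factor whose product with $R^{-1}$ has been estimated. Hence
$$|E_+R^{-1}|\le(C/H+C_H\kappa)\,\kappa_j\sigma.\tag{4.10}$$

**d4) Conclusion.** Choose $H$, and then $\kappa$, so that $C/H+C_H\kappa\le4^{-\tau}\Theta^{-1}$. Since $R_+\ge R$, estimates (4.9) and (4.10) give (4.4) for $j+1$.

We have $s_+\le s/4$. So there is a cut-off in $\xi$ of norm at most $C$, supported in $O$ and equal to $1$ on the $s_+$-neighbourhood of $\Pi_j$. Multiply the increments of $\lambda,U,J,Y$ by it. They are now defined on all of $\Pi$, and they satisfy (4.3). ∎

## 5. Proof of Theorems 2 and 3

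### a) Proof of Theorem 2

Let $|k|>K^*$. In the case $\alpha=1$, choose $j$ with $N_j/2<|k|\le N_j$ and put $d=d_{kab}^{(j)}$. In the other case put $d=d^*_{kab}$. By (4.7), the failure of (2.3) implies $|d|<2\gamma|k|^{-\tau}$.

By (4.8) in the first case, and by Theorem 1(2) in the second,
$$\|d-\mathrm i\langle k,\omega^0\rangle\|_{C^\alpha}\le C+c'|k|,$$
where $c'$ is as small as we please. Fix $K^*$ large, and cover $\Pi$ by finitely many cubes of side $c_2$. On each cube, (H3) provides a directional derivative of $\operatorname{Im}d$, of order $q\le\alpha$, with modulus at least $c_2|k|/2$.

If $q=0$, there is no resonance in the cube. Otherwise Lemma A.1 and Fubini's theorem bound the resonant measure by $C(\gamma|k|^{-\tau-1})^{1/\alpha}$. This is summable in $k$ because $\tau+1>\alpha n$.

For $|k|\le K^*$, the perturbed divisors differ from the unperturbed ones by at most $\gamma$. These $k$ contribute at most $\mathfrak m(\gamma)$. ∎

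For $\alpha=1$ this proof uses only (4.3), so it applies to every sequence of states produced by Lemma 2.

### b) Proof of Theorem 3

Choose $\tau>n-1$ and $\zeta>0$ such that
$$l=\frac{3\tau}2+\frac1{2\tau}+3\zeta .$$
Then $\tau>1$ and $l>\tau+1$. Put $\vartheta=\tau/(\tau+1)>\frac12$ and $\rho=\|f\|_l$.

Let $\eta>0$ be small in terms of $\tau,\zeta,l$. Take $\kappa_j=\kappa_0N_j^{-\eta}$, with $\kappa_0$ a fixed constant small enough for Lemma 2. Until the last step, constants may depend on $\gamma$ and $\eta$.

At step $j$ write $N=N_j$, $i=\lfloor(1-\eta)j\rfloor$ and $\bar N=N_i$. Define
$$f_j=\sum_{i'<i}\Delta_{i'}f,\qquad \phi_j=f-f_j,\qquad h_{j+1}=S_{2N}[\phi_{j+1}(K_j)].$$
On the real domain, $\phi_j=O(\rho\bar N^{-l})$ and $D\phi_j=O(\rho\bar N^{1-l})$, together with one $\xi$-derivative. Since $l>\tau+1$, condition (4.2) and the first condition in (4.6) hold for small $\rho$.

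Call a function *negligible* if its norm $|\cdot|_j$ on the strip $r_j$ is at most $C\rho^{1/2}N^{-2\tau-\eta}$. We must choose $\Pi_j$ and a small $v_j$ such that $F_j-L_jv_j$ is negligible. For $j\le j_0$, with $j_0$ fixed, we take $v_j=0$ and impose only (4.5); this works when $\rho$ is small. From now on $j>j_0$, with $j_0$ large.

**Step 1. Reduction to one frequency band.** We have
$$F_j=F+(1-S_{2N})[(f_{j+1}-f_j)(K_j)]+S_N[\phi_j(K_j)-\phi_j(K_{j-1})],$$
where
$$F=(S_{2N}-S_N)[\phi_j(K_j)].$$

The last term is $O(\rho\bar N^{1-l}N^{-\tau})$, by (4.3) and (4.8). In the middle term, replacing $K_j$ by $K_i$ costs $O(\rho\bar N^{1-l-\tau})$. The function $(f_{j+1}-f_j)(K_i)$ is $O(\rho)$ on the strip $r_i$, so $1-S_{2N}$ makes it $O(\rho(\bar N/N)^p)$ for every $p$. Thus both terms are negligible.

The spectrum of $F$ lies in $N\le|k|\le4N$. Summing (4.3), we obtain on the real torus
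$$|K_j(\xi)-K_j(\xi')|\le C\sum_{i'}N_{i'}^{-\tau}\min(1,N_{i'}^{\tau+1}|\xi-\xi'|)\le C|\xi-\xi'|^\vartheta.\tag{5.1}$$
Let $w_0\asymp N^{-1/\vartheta}$ be a power of $2$, and put $F_*=\rho\bar N^{-l}$. Then
$$|F(\xi)|\le CF_*,\qquad|F(\xi)-F(\xi')|\le CF_*(|\xi-\xi'|/w_0)^\vartheta.\tag{5.2}$$

**Step 2. A damped norm.** Let $\|\cdot\|$ be the norm of $L^2(\mathbb T^n)$. For $\sigma>0$ put
$$[\Phi]_{\sigma,\xi}=\inf_{v\in C^\infty}\big(\|v\|+\sigma^{-1}\|\Phi-L_j(\xi)v\|\big)\le\sigma^{-1}\|\Phi\| .$$
Let $w_*$ be the least power of $2$ that is at least $\bar N^{-\tau-1}$. For small $\eta$ we have $w_*\le w_0\le1/N$.

Suppose $\xi_0\in\Pi_{j-1}$, $w\ge w_*$ and $|\xi-\xi_0|\le Cw$. Freeze $M=M_i(\xi_0)$ and $\mathcal A=\mathcal A_i(\xi_0)$. Then
$$L_j(\xi)(Mu)=M(\partial_{\omega_j(\xi)}-\mathcal A)u+\mathcal Ou,\tag{5.3}$$
where $\mathcal O$ is a matrix function with $|\mathcal O|\le C\bar Nw$.

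Indeed, for $\xi=\xi_0$, the relations (4.1)–(4.4) give $|\mathcal O|\le C\bar N^{-\tau}\le C\bar Nw$, even on the strip $r_j$. Moving $\xi$ changes $\omega_j\cdot\partial_\theta M$ by $O(\bar Nw)$. By (5.1), it changes $\mathcal A^0+Df_j(K_j)P$ by $O(w^\vartheta)$, and $w^\vartheta\le\bar Nw$.

Let $\pi_a$ be the spectral projections of $\mathcal A$, let $g=M^{-1}\Phi$, and put $\delta_{ka}(\xi)=\mathrm i\langle k,\omega_j(\xi)\rangle-\mu_a(\mathcal A)$. For $\sigma\ge\bar Nw$, substitute $v=Mu$ and minimize mode by mode. This gives
$$[\Phi]^2_{\sigma,\xi}\asymp\sum_{k,a}\frac{|\pi_a\hat g_k|^2}{(\sigma+|\delta_{ka}(\xi)|)^2}.\tag{5.4}$$

**Step 3. Averaging.**

**Lemma 3.** *Let $\Phi$ be independent of $\xi$, with spectrum in $N\le|k|\le4N$. Let $w_*\le w'\le w\le1/N$ be powers of $2$, and let $Q\subset\Pi$ be a dyadic cube of side $w$. Then*
$$\int_{Q\cap\Pi_{j-1}}[\Phi]^2_{Nw',\xi}\,d\xi\le\frac{C|Q|\,\|\Phi\|^2}{N^2ww'} .$$

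**Proof.** For a cube $Q$ of side $w$ meeting $\Pi_{j-1}$, put
$$X(Q)=\|\Phi\|^2+\sup_{\xi\in Q\cap\Pi_{j-1}}[\Phi]^2_{Nw,\xi}.$$
Put $X(Q)=0$ for the other cubes. We first show that, if $w/w'\le N/\bar N$, the dyadic subcubes $Q'$ of side $w'$ satisfy
$$\sum_{Q'\subset Q}|Q'|X(Q')\le C\frac w{w'}|Q|X(Q).\tag{5.5}$$

Fix $\xi_0\in Q\cap\Pi_{j-1}$. Since $Nw'\ge\bar Nw$, formula (5.4) holds with $\sigma=Nw'$ throughout $Q$. The matrix $M^{-1}$ is bounded on the strip $1/\bar N$. Hence the modes of $g$ outside $N/2\le|k|\le5N$ are smaller than any power of $N^{-1}$ times $\|\Phi\|$. They contribute $O(\|\Phi\|^2)$.

For the remaining modes, $Nw'+|\delta_{ka}|$ is constant on each $Q'$ up to a bounded factor. We claim that
$$\frac1{|Q|}\int_Q\frac{d\xi}{(Nw'+|\delta_{ka}(\xi)|)^2}\le C\frac w{w'}\,\frac1{(Nw+|\delta_{ka}(\xi_0)|)^2}.$$
The oscillation of $\delta_{ka}$ on $Q$ is at most $CNw$, so the claim is clear when $|\delta_{ka}(\xi_0)|\ge2CNw$. Otherwise $\langle k,\omega_j\rangle$ is bounded on $Q$. By (4.8), $\omega_j$ is $C^1$-close to $\omega^0$, so (H3) must hold with $q=1$. Thus $|\partial_v\langle k,\omega_j\rangle|\ge cN$ on $Q$. Integration along lines parallel to $v$ bounds the left side by $C/(N^2ww')$, which proves the claim.

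Sum the claim over $k$ and $a$, and use (5.4) at $\xi_0$ with $\sigma=Nw$. This proves (5.5).

Since $N/\bar N\ge N^\eta$, any ratio $w/w'$ allowed in the lemma is reached by at most $1+(\tau+1)/\eta$ applications of (5.5). At the top level, $X(Q)\le2\|\Phi\|^2/(Nw)^2$. The lemma follows. ∎

Let $\Pi'$ consist of the points of $\Pi_{j-1}$ that satisfy (4.5) and whose dyadic cube of side $w_0$ lies in $\Pi$. Let $\sigma=Nw'$, with $w_*\le w'\le w_0$ a power of $2$.

Write $F(\xi)$ as a telescoping sum of its values at the centres of the dyadic cubes containing $\xi$, of sides $w=w_0,w_0/2,\dots,w'$, plus a remainder. By (5.2), the term of level $w$ is constant on cubes of side $w$ and has size $CF_*(w/w_0)^\vartheta$. The remainder has size $CF_*(w'/w_0)^\vartheta$. Apply Lemma 3 to each term and the trivial bound to the remainder. Since $\vartheta>\frac12$,
$$
\Big(\int_{\Pi'}[F(\xi)]^2_{\sigma,\xi}\,d\xi\Big)^{1/2}
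\le CF_*\sum_w\frac{(w/w_0)^\vartheta}{(\sigma Nw)^{1/2}}
\le\frac{CF_*}{(\sigma Nw_0)^{1/2}}.\tag{5.6}
$$
For $\sigma>Nw_0$ we have the trivial bound $CF_*/\sigma$ instead.

**Step 4. Choice of $\Pi_j$ and $v_j$.** For $\xi\in\Pi'$, use the notation of Step 2 with $\xi_0=\xi$ and $\Phi=F(\xi)$. Put $\sigma_*=Nw_*\asymp N^{-\tau+(\tau+1)\eta}$ and
$$V(\xi)=\sum_a\sum_{|k|\le5N}\frac{|\pi_a\hat g_k|}{\sigma_*+|\delta_{ka}|}.$$
By (4.5), the numbers $\langle k,\omega_j\rangle$ with $|k|\le5N$ are $cN^{-\tau}$-separated. So for $\sigma\ge\sigma_*$, at most $C\sigma N^\tau$ terms have $|\delta_{ka}|\le2\sigma$. Cauchy–Schwarz and (5.4) give
$$V(\xi)\le C\sum_{\sigma=2^p\sigma_*,\ p\ge0}(\sigma N^\tau)^{1/2}[F(\xi)]_{\sigma,\xi}.$$
By (5.6) and the choice of $l$,
$$\|V\|_{L^2(\Pi')}\le CF_*\Big(\frac{N^{\tau-1}}{w_0}\Big)^{1/2}\log N\le C\rho\,\bar N^{-l}N^{\frac\tau2+\frac1{2\tau}}\log N\le C\rho N^{-\tau-2\zeta}.$$
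Define
$$\Pi_j=\{\xi\in\Pi':V(\xi)\le\rho^{1/2}N^{-\tau-\zeta}\}.$$
Chebyshev's inequality gives $\operatorname{meas}(\Pi'\setminus\Pi_j)\le C\rho N^{-2\zeta}$.

For $\xi_0\in\Pi_j$, put
$$v_{\xi_0}=M\sum_{|k|\le5N,\ |\delta_{ka}|\ge\sigma_*}\frac{\pi_a\hat g_k}{\delta_{ka}}\,e^{\mathrm i\langle k,\theta\rangle},$$
with everything evaluated at $\xi_0$. This function is real by conjugation symmetry, and it is bounded by $CV(\xi_0)$ on the strip $2r_j$. By (5.3), on the strip $r_j$ and for every $p$,
$$|F(\xi_0)-L_j(\xi_0)v_{\xi_0}|\le C\sigma_*V(\xi_0)+C_p\,\rho N^{-p}.$$
This is negligible once $(\tau+2)\eta\le\zeta$.

On the ball $|\xi-\xi_0|<3s_j$, estimate (4.8) gives
$$|F(\xi)-F(\xi_0)|_j\le C\rho\bar N^{1-l}N^{-\tau},\qquad|(L_j(\xi)-L_j(\xi_0))v_{\xi_0}|_j\le CN^{-\tau}V(\xi_0).$$
So $F-L_jv_{\xi_0}$ is negligible on this ball.

Take a maximal $s_j$-separated subset of $\Pi_j$. Glue the corresponding functions $v_{\xi_0}$ by a partition of unity on $O$, subordinate to these balls and with norms at most $C$. The operator $L_j$ does not differentiate in $\xi$. Hence the resulting $v_j$ satisfies (4.6) when $\rho$ is small.

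**Step 5. Conclusion.** The iteration can be continued indefinitely, and $h_j\to0$. As in Section 4c, we obtain a reducible torus for each $\xi\in\bigcap\Pi_j$. It is of class $\hat C^{\tau+\eta}\subset C^{n-1}$.

By (4.7), a point of $\Pi_\gamma$ can be removed only for being near $\partial\Pi$ or for having a large value of $V$. The first kind of removal has total measure $O(N_{j_0}^{-1})$, and the second has total measure $O(\rho)$. Both are at most $\gamma$ if $j_0$ is large and then $\rho$ is small. By part a), $\operatorname{meas}(\Pi\setminus\Pi_\gamma)\le C\gamma+\mathfrak m(\gamma)$, with $C$ independent of $\gamma$. ∎

## 6. Proof of Theorem 4

We use complex normal coordinates. Both constructions end with the chain
$$\dot z_1=\mathrm i\beta z_1+F,\qquad\dot z_{p+1}=\mathrm i2^p\beta z_{p+1}+\epsilon z_p^2\quad(1\le p<p_0).\tag{6.1}$$
The systems are triangular and the divisors do not vanish. So the components of an invariant graph are determined successively by their Fourier coefficients.

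### a) Proof of (i)

Choose $\omega$ with
$$0<\liminf_{|k|\to\infty}|k|^\tau|\langle k,\omega\rangle|<\infty .$$
For $\tau=n-1$, any badly approximable vector will do. For $\tau>n-1$, take $\omega=(1,x,x')$, where the continued fraction denominators of $x$ satisfy $q_{j+1}\asymp q_j^\tau$ and $x'\in\mathbb R^{n-2}$ is typical.

Fix a prime $\mathfrak p>2^{p_0}$. There are infinitely many primitive $k$ with $|\langle k,\omega\rangle|\le C|k|^{-\tau}$, and infinitely many of them lie in one class $k^0\not\equiv0\pmod{\mathfrak p}$. Put $\beta=-\langle k^0,\omega\rangle/\mathfrak p$. Then
$$\langle k,\omega\rangle-s\beta=\langle\mathfrak pk+sk^0,\omega\rangle/\mathfrak p .$$
The vector $\mathfrak pk+sk^0$ is nonzero when $k\neq0$ and $|s|\le2^{p_0}$. So the linear part of (6.1) satisfies (2.3). There is also a sequence $k_j$, with $|k_{j+1}|\ge2|k_j|$, such that $\delta_j=\langle k_j,\omega\rangle-\beta$ has modulus comparable to $|k_j|^{-\tau}$.

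*The case $l<2\tau$.* Take $F=\epsilon|k_j|^{-l}e^{\mathrm i\langle k_j,\varphi\rangle}$. An invariant graph must have $z_p=c_pe^{\mathrm i2^{p-1}\langle k_j,\varphi\rangle}$, where
$$|c_1|=\frac{\epsilon|k_j|^{-l}}{|\delta_j|},\qquad|c_{p+1}|=\frac{\epsilon|c_p|^2}{2^p|\delta_j|}.$$
For fixed $\epsilon$ this gives $|c_p|\asymp|k_j|^{-\tau+2^{p-1}(2\tau-l)}$. Choose $p_0$ so that the exponent for $p=p_0$ is positive. Then $|c_{p_0}|>1$ for large $j$, and there is no invariant graph.

*The endpoint.* Take $p_0=2$ and
$$F=\epsilon\sum_jj^{-1}\delta_j^2e^{\mathrm i\langle k_j,\varphi\rangle}.$$
The perturbation is $O(\epsilon)$ in each of the norms in (i). Let the tangential frequency and the two normal eigenvalues vary freely near $(\omega,\mathrm i\beta,2\mathrm i\beta)$, and call them $\xi$.

Suppose Theorem 1 held. The map from $\xi$ to the perturbed frequencies and eigenvalues would be continuous and close to the identity. By Brouwer's theorem, it would take the value $(\omega,\mathrm i\beta,2\mathrm i\beta)$ at some $\xi$, and this $\xi$ would lie in $\Pi_\gamma$.

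We check that $\xi$ itself equals that value. The tangential frequency is unperturbed. In the order $(\varphi,z_1,\bar z_1,z_2,\bar z_2)$, the variational equation is lower triangular with constant diagonal. Diagonalizing $\mathcal A^*$ gives a frame $\hat M$ close to the identity. Each leading principal minor $\mathcal D$ of $\hat M$ satisfies $\partial_\omega\mathcal D=c\mathcal D$, where $c$ is the corresponding partial sum of the differences between unperturbed and perturbed eigenvalues. Since $\mathcal D$ is close to $1$, averaging gives $c=0$. Hence $\xi=(\omega,\mathrm i\beta,2\mathrm i\beta)$.

On the torus, therefore, $z_1=-\mathrm i\epsilon\sum j^{-1}\delta_je^{\mathrm i\langle k_j,\varphi\rangle}$. Consider the column of $\hat M$ belonging to $\mathrm i\beta$. Its $\varphi$-component vanishes, and its $z_1$-component is a constant $c'\ne0$. Its $z_2$-component $W$ solves
$$(\partial_\omega-\mathrm i\beta)W=2\epsilon c'z_1 .$$
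So $W$ is a nonzero multiple of $\sum j^{-1}e^{\mathrm i\langle k_j,\varphi\rangle}$. By Fejér's theorem, this is not the Fourier series of a continuous function, which is a contradiction. ∎

### b) Proof of (ii)

The factor $\xi_0$ only changes time, so we set it equal to $1$. Put $\nu=n-1$ and $\omega=(1,y)$. The normal eigenvalues will be $\pm\mathrm i\beta$, for finitely many distinct $\beta\in(0,\frac14)$. Then (H2), (H3) and $\mathfrak m(\gamma)\to0$ hold.

The construction has finitely many stages. At each stage, the normal coordinates of the torus locate the parameter $y$ in a small cube. The next forcing term reads these coordinates and concentrates on the modes that resonate in that cube.

Fix $\eta>0$, small in terms of $n$ and $l_*-l$. For $k=(k_0,k')$, write $\delta_k(y)=\langle k,\omega\rangle-\beta$. For almost every $y$, each of our $\beta$ and all large $N$, the following hold.

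- **(G1)** For $|k'|\le4N$ we have $|\delta_k(y)|\ge N^{-\nu-\eta}$, and also $|\langle k,\omega\rangle|\ge N^{-\nu-\eta}$ if $k\ne0$.
- **(G2)** Every ball of radius $N/2$ in $\mathbb R^\nu$ contains a $k'$ such that $|\delta_k(y)|\le N^{-\nu+\eta}$ for some $k_0$.

Property (G1) holds for every $\eta>0$ by the Borel–Cantelli lemma. For (G2), put $\eta'=\eta/n$ and $N_1=N^{1-\eta'}$. The convex body
$$\{|k'|\le N_1,\ |\langle k,\omega\rangle|<N_1^{-\nu-\eta'}\}$$
has volume comparable to $N_1^{-\eta'}$ and contains no nonzero integer point. By Minkowski's second theorem, every translate of its $CN_1^{\eta'}$-fold dilate contains an integer point. This gives (G2).

Fix a set $\mathcal G$ of almost full measure on which (G1) and (G2) hold for all $N$ beyond a common bound.

**One stage.** A stage has a scale $N$ and an exponent $0\le b\le n$. Put
$$a=l+3\eta+\frac{n-b}2-\nu,$$
and divide the parameter space into cubes $Q$ of side $N^{-b}$. For each $Q$, and each frequency $\beta$ used at this stage, let $\mathcal K_Q$ be the set of $k$ such that $|k'|\le2N$ and $|\delta_k(y)|\le N^{-\nu+\eta}$ for some $y\in Q\cap\mathcal G$. By (G1), $\#\mathcal K_Q\le CN^{n-b+2\eta}$.

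With independent standard complex Gaussians $\zeta_{Q,k}$, chosen independently for the different $\beta$, put
$$F_Q(\varphi)=N^{-a-\nu}\sum_{k\in\mathcal K_Q}\zeta_{Q,k}e^{\mathrm i\langle k,\varphi\rangle}.$$
Its standard deviation at each point is $O(N^{-l-2\eta})$. Gaussian tail bounds on a net, together with Bernstein's inequality, show that with probability tending to $1$,
$$\sup|F_Q|\le N^{-l-\eta}\quad\text{and}\quad|\zeta_{Q,k}|\le N^\eta\qquad\text{for all }Q,k.\tag{6.2}$$
For $y\in Q\cap\mathcal G$, the invariant graph of $\dot z=\mathrm i\beta z+F_Q(\varphi)$ is
$$z(\varphi,y)=N^{-a-\nu}\sum_{k\in\mathcal K_Q}\frac{\zeta_{Q,k}}{\mathrm i\delta_k(y)}e^{\mathrm i\langle k,\varphi\rangle}.\tag{6.3}$$
The first stage has $b=0$, so it has a single cube.

**Passing to the next stage.** Suppose $a>\nu-10\eta$. We use $m_0$ different frequencies at this stage, and let $\mathbf z\in\mathbb C^{m_0}$ be the vector of the functions (6.3).

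Let $y,y'\in\mathcal G$ satisfy $|y-y'|\ge6N^{-n+\eta}$. Apply (G2) at $y$ to the ball centred at $N(y-y')/|y-y'|$. It gives $k$ with $|k'|\le2N$ and
$$|\delta_k(y)|\le N^{-\nu+\eta},\qquad|\delta_k(y')|\ge2N^{-\nu+\eta}.$$
Let $Q$ be the cube containing $y$. For any $\varphi,\varphi'$, the coefficient of $\zeta_{Q,k}$ in $z(\varphi,y)-z(\varphi',y')$ has modulus at least $\frac12N^{-a-\eta}$. Hence
$$\mathbb P\big(|\mathbf z(\varphi,y)-\mathbf z(\varphi',y')|\le3N^{-a-2\eta}\big)\le(CN^{-2\eta})^{m_0}.$$

By (G1) and (6.2), $\mathbf z$ is $N^{C}$-Lipschitz on each set $\mathbb T^n\times(Q\cap\mathcal G)$, with an exponent independent of $m_0$. Take a union bound over a net of polynomial size in these sets. If $m_0\eta$ is large, we obtain a realization satisfying (6.2) and
$$|\mathbf z(\varphi,y)-\mathbf z(\varphi',y')|\ge N^{-a-2\eta}\quad\text{for all }\varphi,\varphi'\text{ and all }y,y'\in\mathcal G\text{ with }|y-y'|\ge7N^{-n+\eta}.\tag{6.4}$$

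Define the next stage by
$$N_+=N^{a+2\eta},\qquad b_+=\min\Big\{n,\frac{n-2\eta}{a+2\eta}\Big\}.$$
Its cubes have side at least $N^{-n+2\eta}$. Remove from $\mathcal G$ the points within $4N^{-n+\eta}$ of their faces. This costs measure $O(N^{-\eta})$.

By (6.4), the sets $\mathbf z(\mathbb T^n\times(Q\cap\mathcal G))$, for the new cubes $Q$, are $1/N_+$-separated. Choose smooth functions $\chi_Q$ equal to $1$ on these sets, with disjoint supports and with $|D^p\chi_Q|\le C_pN_+^p$. Force each variable of the new stage by
$$\sum_Q\chi_Q(\mathbf z)F_Q(\varphi),$$
where the $F_Q$ now belong to the new stage. By (6.2), this function has $C^l$ norm $O(N_+^{-\eta})$. On an invariant graph with $y\in Q\cap\mathcal G$, it equals $F_Q(\varphi)$ exactly. So (6.3) holds at the new stage too.

**Termination.** The exponents satisfy
$$a_+=l+1-\frac n2-\frac n{2a}+O(\eta),\qquad\text{while}\qquad l_*=\nu+\frac n{2\nu}+\frac n2-1 .$$
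The function $a+n/(2a)$ is increasing for $a\ge\nu$. Therefore, as long as $a>\nu-10\eta$,
$$a_+\le a-(l_*-l)+O(\eta)\le a-\tfrac12(l_*-l).$$
After a number of stages independent of $N$, we reach $a\le\nu-10\eta$.

**The last stage.** Here we use one variable $z_1$ and append the chain (6.1). Let $N$ be the scale of this stage. For $y\in\mathcal G$, put
$$u(t)=e^{-\mathrm i\beta t}z_1(t\omega,y),\qquad t_*=N^{\nu-7\eta}.$$
By (G2), the Gaussian $u(0)$ has variance at least $N^{-2a-2\eta}$. By the separation in (G1), for $0\le t\le t_*$,
$$
\begin{aligned}
\mathbb E|u(t)-u(0)|^2&\le N^{-2a-2\nu}\sum_{k\in\mathcal K_Q}\min(t^2,4\delta_k^{-2})\\
&\le CN^{-2a-2\nu}(t^2+tN^{\nu+\eta})\le CN^{-2a-6\eta}.
\end{aligned}
$$
So with probability $1-O(N^{-\eta})$,
$$|u(0)|\ge N^{-a-2\eta},\qquad\frac1{t_*}\int_0^{t_*}|u(t)-u(0)|^2dt\le N^{-\eta}|u(0)|^2 .$$
By Fubini's theorem, some realization satisfies (6.2) and gives these inequalities for all $y\in\mathcal G$ outside a set of measure $o(1)$.

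For such $y$, follow the orbit through $\varphi=0$ on an invariant graph, and put
$$Y_p(s)=\epsilon t_*\,e^{-\mathrm i2^{p-1}\beta t_*s}z_p(t_*s),\qquad0\le s\le1 .$$
Then $Y_{p+1}'=Y_p^2$ and $|Y_1(0)|\ge\epsilon N^\eta$. Lemma A.4 gives
$$\sup|z_{p_0}|\ge c\,(\epsilon N^\eta)^{2^{p_0-1}}/(\epsilon N^\nu).$$
If $2^{p_0-1}\eta>\nu$, this exceeds $1$ for large $N$. So there is no invariant graph.

The numbers of stages and of variables, and hence the matrix $A$, depend only on $n$ and $l$. Every scale is a fixed positive power of the first one. As the first scale tends to infinity, the $C^l$ norm of the perturbation is $O(\epsilon)+o(1)$, and the measure removed from $\mathcal G$ is $o(1)$. Since $\epsilon$ and the measure of the complement of $\mathcal G$ can be taken arbitrarily small, (ii) follows. ∎

## Appendix

### A.1. A measure estimate

**Lemma A.1** ([R01]). *If a real function $u$ on an interval satisfies $|u^{(q)}|\ge c>0$, with $q\ge1$, then $\operatorname{meas}\{|u|\le\delta\}\le C_q(\delta/c)^{1/q}$.*

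### A.2. Matrices with several scales

Write $J=\binom{J'}{J''}$, so that $A=A^0+J'P_1$ and $B=J''P_1$. Let $N\ge1$ and $R=\min(1,NP_1)$.

**Lemma A.2.** *For $|J|\le c$, the following statements hold uniformly in $\varepsilon$ and $N$.*

1. *$A$ has simple nonzero eigenvalues $\mu_b$. Let $\pi_b'$ be its spectral projections, and let $\pi_0,\dots,\pi_m$ be those of $\mathcal A$. Then $\pi_a$, $\pi'_b$, $R\pi_b'R^{-1}$ and $(\mu_b-\mu_b^0)/p_b$ are analytic in $J$, and are bounded together with their $\xi$-derivatives up to order $\alpha$. The last of these vanishes at $J=0$, and $d\mu_b=\operatorname{tr}(\pi_b'\,dA)$.*
2. *There is a real $n\times m$ matrix $\Gamma$ with $\Gamma R^{-1}=\Gamma$ such that $\Gamma$ and $N(\Gamma A-B)R^{-1}$ have the same analyticity and bounds, and vanish at $J=0$.*

**Proof.** 1. Consider the circle $|z-\mu_b^0|=c't_b$, with $c'$ small. By (2.2), on this circle
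$$(z-\mathcal A^0)^{-1}=O(1/t_b),\qquad T(z-A^0)^{-1}=O(1).$$
Also $P_1\le T$, and both matrices commute with $A^0$. So the Neumann series converge for the resolvents of $\mathcal A$, of $A$ and of $P_1AP_1^{-1}=A^0+P_1J'$, and they are $O(1/t_b)$. The same bound holds for their $\xi$-derivatives, because the derivatives of $A^0$ are bounded multiples of $T$.

Integration around the circle bounds $\pi_b$, $\pi_b'$ and $P_1\pi_b'P_1^{-1}$. It also bounds $\pi_0=1-\sum_{b\ge1}\pi_b$. Since $R_{aa}/R_{cc}\le\max(1,p_a/p_c)$, the bound for $R\pi_b'R^{-1}$ follows entry by entry.

Let $\pi^0_b$ be the value of $\pi_b'$ at $J=0$. Taking the trace of $\pi_b'A\pi_b^0$ in two ways gives
$$\mu_b-\mu_b^0=p_b\,\frac{\operatorname{tr}(\pi_b'J'\pi_b^0)}{\operatorname{tr}(\pi_b'\pi_b^0)}.$$
The formula for $d\mu_b$ is the usual one for a simple eigenvalue.

2. Let $\chi$ be the projection onto the coordinates with $Np_b\ge1$. It commutes with $\bar A$. Write $A=\tilde AT$, where $\tilde A=\bar A+J'P_1T^{-1}$, and put
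$$\Gamma=J''P_1T^{-1}\chi(\chi\tilde A\chi)^{-1}\chi,$$
the inverse being taken on the range of $\chi$. Then $\Gamma R^{-1}=\Gamma$ and $(\Gamma A-B)\chi=0$. Moreover,
$$(\Gamma A-B)(1-\chi)R^{-1}=N^{-1}(\Gamma J'-J'')(1-\chi).\qquad∎$$

### A.3. Small divisors

**Lemma A.3.** *Let $|J|_j\le c$. Suppose that on an open set of parameters, for $0<|k|\le4HN_j$ and $1\le|\beta|\le\alpha$,*
$$|d_{kab}|\ge\tfrac14\gamma|k|^{-\tau},\qquad s_j^{|\beta|}|\partial_\xi^\beta d_{kab}|\le|d_{kab}| .$$
*Let $z$ and $y$ be real analytic with mean zero. Then the equations*
$$(\partial_\omega-\mathcal A)w=S_{HN_j}z,\qquad\partial_\omega W-\mathcal AW+WA=S_{HN_j}y$$
*have real solutions with mean zero. On the strip where the data are given,*
$$|w|_j\le C_H\sigma_j^{-1}|z|_j,\qquad|WR_j^{-1}|_j\le C_H\sigma_j^{-1}|yR_j^{-1}|_j .$$

**Proof.** The Fourier coefficients are
$$\hat w_k=\psi\Big(\frac k{HN_j}\Big)\sum_a\frac{\pi_a\hat z_k}{d_{k0a}},\qquad\hat W_k=\psi\Big(\frac k{HN_j}\Big)\sum_{a,b}\frac{\pi_a\hat y_k\pi_b'}{d_{kba}} .$$
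Following Rüssmann [R75], observe that the numbers $\langle k,\omega\rangle$ with $|k|\le2HN_j$ are $c_H\sigma_j$-separated, and that every divisor has modulus at least $c_H\sigma_j$. Hence
$$\sum_{0<|k|\le2HN_j}|d_{kab}|^{-2}\le C_H\sigma_j^{-2}.$$
Apply Cauchy–Schwarz and Parseval on each torus $\operatorname{Im}\theta=\text{const}$, and use Lemma A.2(1). The $\xi$-derivatives are treated in the same way, since $s_j^{|\beta|}|\partial_\xi^\beta d_{kab}^{-1}|\le C|d_{kab}|^{-1}$. ∎

### A.4. An amplification lemma

**Lemma A.4.** *For each $p$ there is $c_p>0$ with the following property. Suppose that $Y_{q+1}'=Y_q^2$ on $[0,1]$ for $1\le q<p$, and that $\|Y_1-\lambda\|_{L^2}\le c_p|\lambda|$ for a constant $\lambda\ne0$. Then $\|Y_p\|_{L^2}\ge c_p|\lambda|^{2^{p-1}}$.*

**Proof.** Replacing $Y_q$ by $\lambda^{-2^{q-1}}Y_q$, we may assume $\lambda=1$. If the lemma fails, there is a sequence of solutions with $Y_1\to1$ and $Y_p\to0$ in $L^2$.

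We show by induction that, along a subsequence, $Y_q/\lambda_q$ converges in $L^2$ to a nonzero polynomial $\mathcal P_q$, for some numbers $\lambda_q\ge1$. This holds for $q=1$. For the inductive step, put $\lambda_{q+1}=\max(|Y_{q+1}(0)|,\lambda_q^2)$. Along a subsequence, $Y_{q+1}/\lambda_{q+1}$ converges to
$$c+c'\int_0^s\mathcal P_q^2,\qquad\max(|c|,c')=1,$$
which is a nonzero polynomial. For $q=p$ this contradicts $Y_p\to0$. ∎
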